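\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}
\title{Julia sets and Green currents in birational dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pd}{\mathbb{P}^2}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{{\bf M}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\jac}{Jac}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theo}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\begin{abstract}
Let $f$ be an algebraically stable birational map of a rational surface, with dynamical degree larger than $1$. We prove that the support of the Green current is exactly the locus where the iterates of $f$ fail to be equicontinuous, once finitely many explicit curves are collapsed. Nothing is assumed about the recurrence of the indeterminacy points. When there is no curve to collapse, the Julia set equals the support of the Green current, the closure of any stable manifold, and the boundary of any attracting basin, and the two-sided Fatou set is Kobayashi hyperbolic.
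\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a birational self map of a smooth complex rational surface $X$, with dynamical degree $\lambda>1$. By the work of J.~Diller and C.~Favre \cite{df}, finitely many blow-ups make $f$ algebraically stable. The normalized pull backs $\lambda^{-n}(f^{\pm n})^*\omega$ of a K\"ahler form then converge to the {\em Green currents} $T^\pm$. The ergodic theory of $f$ is built on these currents (E.~Bedford and J.~Diller \cite{bd}, R.~Dujardin \cite{du}). Its topological counterpart starts from the {\em Julia sets} $J^\pm$. Here $X\setminus J^+$ is the largest open set on which the maps $f^n$, $n\geq0$, are holomorphic and form a normal family, and $J^-$ is the analogous set for $f^{-1}$. To pass from one theory to the other, one needs the equality
\begin{equation}\label{eq_question}
J^+=\supp T^+ .
\end{equation}

For polynomial automorphisms of $\cc^2$, (\ref{eq_question}) underlies the theorem of E.~Bedford and J.~Smillie \cite{bs} that $J^+$ is the closure of every stable manifold and the boundary of every basin. For holomorphic maps of projective space, the equality is due to J.E.~Forn\ae ss and N.~Sibony \cite{fs} and T.~Ueda \cite{ue}. For automorphisms of compact surfaces, the relation between Green currents, normality and Kobayashi hyperbolicity is understood up to periodic curves \cite{ds,mo,cd}. This covers non rational surfaces, where birational maps with $\lambda>1$ are conjugate to automorphisms.

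In the presence of indeterminacy points, only the inclusion $\supp T^+\subset J^+$ is classical. The converse holds where orbits keep away from the indeterminacy set \cite{fs}. It fails for non invertible maps as simple as $(x,y)\mapsto(x^2,2y)$. For birational maps of $\pd$, Diller \cite{di} related $J^+$, $\supp T^+$ and stable manifolds under separation hypotheses on the indeterminacy orbits. The general case is recorded as open in \cite[\S 2]{du}. The usual argument requires a lower bound for the potential of $T^+$ along the orbit, and in general this potential is very irregular \cite{dg}.\\

We answer the question with no hypothesis on the indeterminacy orbits. It first has to be formulated correctly, since (\ref{eq_question}) depends on the model. Indeed, blow up an attracting fixed point of a H\'enon map whose multipliers have distinct moduli. Then $T^+$ vanishes near the exceptional curve, but the induced map on this curve has a repelling fixed point.

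Call an irreducible curve {\em stagnant} if it is periodic, or if it is contracted both by a positive and by a negative iterate of $f$. We shall see that there are finitely many such curves. Let $N$ be their union, and let $X/N$ be the compact space obtained by collapsing each connected component of $N$ to a point. Define $J^+_N$ as the complement of the largest open set on which the maps $f^n:X\setminus I(f^n)\to X/N$, $n\geq0$, extend to a locally equicontinuous family. Finally, call $p$ a {\em pole} if for some $n\geq1$ the point $p$ is indeterminate for $f^n$ and the curve $f^n(p)$ is not contained in $N$.

\begin{theo}\label{theo_main}
Let $f$ be an algebraically stable birational map of a rational surface, with $\lambda>1$. Then
$$J_N^+=\supp T^+ .$$
If every holomorphic map $\cc\to N$ which omits the poles is constant, and in particular if $N$ is empty, then $J^+=\supp T^+$.
\end{theo}

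The same statement holds for $f^{-1}$. When there is no stagnant curve (see Remark \ref{rmk_empty} for a criterion), we recover the picture familiar from H\'enon maps.

\begin{theo}\label{theo_bs}
Under the assumptions of Theorem \ref{theo_main}, suppose that $N$ is empty. Then
\begin{enumerate}[\em i.]
\item The stable manifold of every saddle periodic point is dense in $J^+$.
\item The boundary of the basin of every attracting cycle is $J^+$.
\item The open set $X\setminus(J^+\cup J^-)$ is Kobayashi hyperbolic, and hyperbolically embedded in $X$.
\item For every non constant holomorphic map $\varphi:\dd\to X$, either $(f^n\circ\varphi)_{n\geq0}$ is a normal family, or for some $r<1$,
$$\limsup_{n\to\infty}\frac1n\log\area\big(f^n\circ\varphi|_{r\dd}\big)\geq\log\lambda .$$
\end{enumerate}
\end{theo}

Two questions are not settled here. We do not decide whether (\ref{eq_question}) holds literally on $\pd$ when $N$ contains an entire curve omitting the poles. We also do not address the problem, raised in \cite{du}, of the geometric intersection of $T^+$ and $T^-$.\\

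The proof replaces bounds on the potential by two estimates on areas. First, outside $\supp T^+$ the areas of iterated disks are $O(\delta^n)$ for some $\delta<\lambda$. This comes from volume estimates of the kind introduced in \cite{fs} and developed by C.~Favre and V.~Guedj \cite{fg} and C.~Favre and M.~Jonsson \cite{fj}. The exceptional superattracting cycles of \S\ref{sec_speed} already appear in these works. Second, there is a gap: away from $N$, areas that grow more slowly than $\lambda^n$ by an exponential factor are bounded. We obtain it by transferring an inequality between degrees to disks, through Ahlfors currents. That inequality follows from Siu's bigness criterion, which is used in the same way in arithmetic dynamics by J.~Xie \cite{x2}.

The degree inequality is proved in \S\ref{sec_growth}, and the exponential estimate in \S\ref{sec_speed}. The gap is the subject of \S\ref{sec_disks}. Both theorems are deduced in \S\ref{sec_julia}.

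\section{Growth of curves and currents}\label{sec_growth}

We embed $X$ in a projective space. We write $H$ for a hyperplane section, $\omega$ for the Fubini-Study form, and $\m(S)=\int S\wedge\omega$ for the mass of a positive current. The indeterminacy set of $f^n$ is $I(f^n)$, and $C(f^n)$ is the union of the curves it contracts. Algebraic stability means that $I(f^n)\cap I(f^{-m})=\emptyset$ for all $n,m\geq0$. Thus the forward orbit of a point of $I(f^{-1})$ never meets $I(f)$. We use the following facts, for $f$ and for $f^{-1}$ (see \cite{df}, \cite[\S2]{du}, \cite{ddg}).
\begin{itemize}
\item[-] Every model of $f$ is dominated by an algebraically stable one.
\item[-] We have $(f^n)^*=(f^*)^n$ on cohomology classes, divisors and positive closed currents.
\item[-] On $H^{1,1}(X)$, $\lambda$ is a simple eigenvalue of $f^*$, with a nef eigenvector $\theta^+$. The other eigenvalues have modulus at most $1$, and $(f^n)^*H\cdot H\asymp\lambda^n$.
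\item[-] The current $T^+=\lim\lambda^{-n}(f^n)^*\omega$ satisfies $f^*T^+=\lambda T^+$. It is extremal and gives no mass to curves. For any smooth closed $(1,1)$ form $\alpha$, the currents $\lambda^{-n}(f^n)^*\alpha$ tend to a multiple of $T^+$.
\end{itemize}

A {\em prime divisor over} $X$ is an irreducible curve $E$ in some iterated blow-up $Y$ of $X$, identified with its strict transforms in higher models. Its image in $X$ is its {\em center}, and $A(E)=1+\ord_E(K_{Y/X})$ is its log discrepancy. The map $f$ permutes the prime divisors over $X$, and $f^n(E)$ always refers to this action. By stability, the set of $n\in\zz$ for which $f^n(E)$ is a curve of $X$ is an interval. We put $d_n(E)=H\cdot f^n(E)$ for these $n$, and $d_n(E)=0$ otherwise. A curve is stagnant if and only if its orbit contains finitely many curves of $X$.

For an effective divisor $D$ and a point $x$ in the center of $E$, we have \cite[9.5.13]{la}
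\begin{equation}\label{eq_skoda}
\ord_E(D)\leq A(E)\mult_xD .
\end{equation}
If a birational map $g$ is holomorphic at the generic point of the center of $E$, then
\begin{equation}\label{eq_jac}
A(g(E))=A(E)+\ord_E(\jac g).
\end{equation}
It follows that log discrepancies relative to a higher model $Y$ satisfy $A_Y\leq A\leq C_YA_Y$. Applying this to a resolution of $f$ gives $A(f(E))\leq CA(E)$.

For a positive closed current $S$, the {\em strict transform} $f^n_\sharp S$ is obtained by restricting $S$ to the complement of $I(f^n)\cup C(f^n)$, pushing forward, and extending by zero. It is dominated by $(f^n)_*S$, and it is closed by the Skoda-El Mir theorem. The aim of this section is the following result.

\begin{prop}\label{prop_growth}
There are finitely many stagnant curves. Given $1\leq\delta<\lambda$ and $M>0$, there exists $m\geq1$ such that every positive closed current $S$ with no mass on $N$ satisfies
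$$\m(f^m_\sharp S)+\m(f^{-m}_\sharp S)\geq M\delta^m\,\m(S).$$
\end{prop}

We need three lemmas.

\begin{lem}\label{lem_big}
There is $c_0>0$ with the following property. Let $m\geq1$, and let $\pi_0:\Gamma\to X$ be a model on which $\pi_{\pm m}=f^{\pm m}\circ\pi_0$ are morphisms. Then the class
$$\pi_m^*H+\pi_{-m}^*H-c_0\lambda^m\pi_0^*H$$
is big. Consequently
\begin{equation}\label{eq_curves}
d_m(E)+d_{-m}(E)\geq c_0\lambda^md_0(E)
\end{equation}
for all $E$ outside a finite set $\Sigma_m$. Moreover, if $S$ is a positive closed current with no mass on curves, then
\begin{equation}\label{eq_diffuse}
\m(f^m_\sharp S)+\m(f^{-m}_\sharp S)\geq c_0\lambda^m\m(S).
\end{equation}
\end{lem}

\begin{proof}
By Siu's criterion \cite[2.2.15]{la}, if $L$ and $L'$ are nef and $L^2>2L\cdot L'$, then $L-L'$ is big. For $L=\pi_m^*H+\pi_{-m}^*H$ we have $L^2\geq2(f^{2m})^*H\cdot H\geq c\lambda^{2m}$ and $L\cdot\pi_0^*H\leq C\lambda^m$. This proves the first assertion.

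A big class is negative on at most finitely many curves, whence (\ref{eq_curves}). The strict transform of $S$ in $\Gamma$ has no mass on curves, so its class is nef \cite{de}. Intersecting it with the big class yields (\ref{eq_diffuse}).
\end{proof}

By a {\em cycle} we always mean a periodic orbit disjoint from $I(f)$. It is {\em critical} if it meets $C(f)$. A critical cycle contains a point of $I(f^{-1})$, so there are finitely many of them. For $q\in I(f^{-1})$, either the orbit of $q$ meets $C(f)$ finitely many times, or it falls into a critical cycle. The next lemma is close to an argument in \cite{x1}.

\begin{lem}\label{lem_cycle}
Let $Z$ be a critical cycle and $C$ a non periodic irreducible curve. Only finitely many of the $C_n=f^{-n}(C)$, $n\geq0$, are curves of $X$ meeting $Z$.
\end{lem}

\begin{proof}
If $C_n$ is a curve through $z\in Z$ and $j\leq n$, then $C_{n-j}$ is a curve through $f^j(z)$. So if the lemma fails and $r$ is the period, some $z\in Z$ lies on all the $C_{kr}$. The map $f^r$ is holomorphic at $z$ but not locally invertible, so near $z$ it factors through the blow-up of $f^r(z)=z$. This blow-up decreases local intersection numbers. Hence $(C_{kr}\cdot C_{(k+1)r})_z$ is a strictly decreasing sequence of positive integers, which is absurd.
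\end{proof}

\begin{lem}\label{lem_exact}
Let $C$ be non periodic, and assume that all the $C_n=f^{-n}(C)$, $n\geq0$, are curves of $X$. Then $H\cdot C_n\asymp\lambda^n$.
\end{lem}

\begin{proof}
We first show that $\mult_qC_n$ is bounded for each $q\in I(f^{-1})$. Near $q$ we have $C_n\leq(f^l)^*C_{n-l}$. So by (\ref{eq_skoda}) it is enough to bound the multiplicities at one point $f^l(q)$ of the orbit. If this point lies in a critical cycle, Lemma \ref{lem_cycle} applies. Otherwise we may choose $l$ so that all the $f^n$ are local biholomorphisms at $f^l(q)$. The multiplicities are then bounded by those of $C$.

Therefore, again by (\ref{eq_skoda}), $f^*C_n-C_{n+1}$ is a divisor supported on $C(f)$ with bounded coefficients. The spectral properties of $f^*$ show that the class of $C_n$ is $a\lambda^n\theta^++O(n^s)$ for some $a\geq0$ and some $s$.

It remains to see that $a\neq0$. Take $m$ with $c_0\lambda^m\geq3$. The $C_n$ are distinct, so by (\ref{eq_curves}) the positive integers $e_n=H\cdot C_n$ satisfy $e_{n+m}+e_{n-m}\geq3e_n$ for large $n$. There are arbitrarily large $n$ with $e_n\geq e_{n-m}$, and for such an $n$ we get $e_{n+km}\geq2^ke_n$ for all $k$. Hence $a>0$.
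\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_growth}]
If $c_0\lambda^m\geq3$, a curve of maximal degree in the orbit of a stagnant curve belongs to $\Sigma_m$. So there are finitely many stagnant curves.

Choose $l$ such that $\kappa=c_0\lambda^l/2>\delta^l$, and let $C$ be a non stagnant curve. Suppose first that its orbit avoids $\Sigma_l$. Then (\ref{eq_curves}) gives, say, $d_l(C)\geq\kappa d_0(C)$. By induction $d_{(k+1)l}\geq2\kappa d_{kl}-d_{(k-1)l}\geq\kappa d_{kl}$, so $d_{kl}(C)\geq\kappa^kd_0(C)$.

Finitely many non stagnant orbits meet $\Sigma_l$. Along each of them the degrees are non zero on an infinite interval, where they are comparable to $\lambda^{|n|}$, by Lemma \ref{lem_exact} for $f$ and $f^{-1}$. Thus $d_m(C)+d_{-m}(C)\geq c\lambda^md_0(C)$ for all $m$ and all curves $C$ in these orbits, with a uniform $c>0$.

So for $m=kl$ with $k$ large, the required inequality holds for all non stagnant curves. By (\ref{eq_diffuse}) it also holds for currents with no mass on curves. We conclude by Siu's decomposition.
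\end{proof}

\section{Speed of convergence to the Green current}\label{sec_speed}

\subsection{Invariant divisors}
An {\em invariant divisor} is an effective $\rr$-divisor $D$ such that $f^*D=\lambda D$. The line at infinity of a H\'enon map is an example. If $C$ and $f(C)$ are curves of $X$, the coefficient of $f(C)$ in $D$ is $\lambda$ times that of $C$. So the components of $D$ are contracted by positive and by negative iterates, and $\supp D\subset N$.

We fix an invariant divisor $D^+$, possibly zero, whose support $B^+$ is maximal, and we let $Q^+$ be the union of the cycles meeting $B^+$. Write $[D^+]=\alpha+dd^cu$ with $\alpha$ smooth. The sets $B^-$ and $Q^-$ are defined in the same way for $f^{-1}$.

\begin{lem}\label{lem_Q}
The set $Q^+$ is a finite union of superattracting cycles, and some iterate $f^k$ contracts each component of $B^+$ to a point of $Q^+$. Moreover $Q^+\subset\supp T^-$.
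\end{lem}

\begin{proof}
We have $f(B^+\setminus I(f))\subset B^+$. For large $k$, the set $f^k(B^+\setminus I(f^k))$ is finite and contains $Q^+$. Its points have forward orbits that avoid $I(f)$ and stay in $B^+$. These orbits are therefore finite and end in $Q^+$, and it suffices to increase $k$.

The function $u\circ f-\lambda u$ is smooth outside $I(f)$. Since $Q^+\subset B^+$ and $f^k$ contracts $B^+$, there is $\e>0$ such that near $Q^+$,
$$\log\dist(f^k(x),Q^+)\leq\e u(x)+O(1),\qquad u(x)\leq\e\log\dist(x,Q^+)+O(1).$$
Hence $f^{k+n}$ vanishes to order at least $\e^2\lambda^n$ at each point of $Q^+$, in local coordinates centered at this point and at its image. In particular the cycles are superattracting.

Let $q\in Q^+$, and let $C\ni q$ be a component of $B^+$. A general $H$ meets $C$ at a point $z\notin I(f^k)$. If $n$ is a large multiple of the period, $f^n$ sends $z$ to $q$ and vanishes there to order at least $c\lambda^n$. So $\mult_qf^n(H)\geq c\lambda^n$. Averaging over $H$, we find that the Lelong number of $\lambda^{-n}(f^n)_*\omega$ at $q$ is at least $c$. By upper semicontinuity, the same holds for $T^-$.
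\end{proof}

We denote by $W^+$ a small open neighborhood of $Q^+$, contained in its basin, with $f(W^+)\subset W^+$. It will be shrunk when needed. Note that $T^+=0$ on $W^+$. We define $W^-$ similarly for $f^{-1}$.

\subsection{Volume estimates}

\begin{prop}\label{prop_speed}
There exists $1<\delta<\lambda$ such that:
\begin{enumerate}[\em i.]
\item if $v$ is quasi-p.s.h.\ and bounded near $Q^+$, then $\|v\circ f^n\|_{L^1}=O(\delta^n)$;
\item for every test form $\eta$, $\langle(f^n)^*\omega-\lambda^nT^+,\eta\rangle=O(\delta^n)$.
\end{enumerate}
In particular, if $B^+=\emptyset$, then $\lambda^{-n}(f^n)^*S$ tends to a multiple of $T^+$ for every positive closed current $S$.
\end{prop}

The proposition rests on a bound for discrepancies.

\begin{lem}\label{lem_discrepancy}
There are $C>0$ and $1<\delta<\lambda$ such that $A(f^n(E))\leq C\delta^nA(E)$ whenever $n\geq0$ and the center of $f^n(E)$ is not a point of $Q^+$.
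\end{lem}

\begin{proof}
For a point $x$ whose orbit avoids $I(f)$, put $\mu_n(x)=\mult_x\jac f^n$. Let $Z$ be a critical cycle not contained in $Q^+$. We claim that $\mu_n=O(\delta^n)$ on $Z$ for some $\delta<\lambda$.

The curves contracted by a positive iterate lie in the backward orbits of the finitely many components of $C(f)$. Let $V$ be the set of those that meet $Z$. It is finite by Lemma \ref{lem_cycle}. For $D\in\rr^V$, let $\Phi(D)$ be the part of $f^*D$ formed by the components meeting $Z$. Then $\Phi$ is an endomorphism of $\rr^V$ with non negative entries, and $(f^j)^*D=\Phi^j(D)$ near $Z$. By the chain rule, the claim holds if the spectral radius of $\Phi$ is less than $\lambda$.

Otherwise, the Perron-Frobenius theorem gives a non zero effective $D_0\in\rr^V$ with $f^*D_0\geq\lambda D_0$. The divisors $D_n=\lambda^{-n}(f^n)^*D_0$ increase and have bounded mass. If a curve $C$ occurs in $D_n$ with coefficient $a>0$ and $f^{-j}(C)$ is a curve of $X$, then the latter occurs in $D_{n+j}$ with coefficient $a\lambda^{-j}$. Hence $\sum_j\lambda^{-j}d_{-j}(C)<\infty$, and by Lemma \ref{lem_exact} the curve $C$ is contracted by a negative iterate. It is also contracted by a positive one. So all the $D_n$ are supported on $N$, and their limit is an invariant divisor meeting $Z$. This contradicts $Z\not\subset Q^+$, and proves the claim.

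Now let $q\in I(f^{-1})$. We have $\mu_n(q)\leq C\delta^n$ for all $n$ such that $f^n(q)\notin Q^+$. This is clear if the orbit of $q$ enters $Q^+$, or meets $C(f)$ finitely often. In the remaining case some $f^l(q)$ lies in a cycle $Z$ as above, and $\mu_n(q)\leq\mu_l(q)+C\mu_{n-l}(f^l(q))$ by (\ref{eq_skoda}).

Finally, (\ref{eq_jac}) applied to $f^{-1}$ shows that $A(f(E))\leq A(E)$ unless $f(E)$ is centered in $I(f^{-1})$. So we may assume that there is a first $j\in[1,n]$ such that $f^j(E)$ is centered at some $q\in I(f^{-1})$. Then $A(f^j(E))\leq CA(E)$, and $f^{n-j}$ is holomorphic at $q$. By (\ref{eq_skoda}) and (\ref{eq_jac}),
$$A(f^n(E))\leq(1+\mu_{n-j}(q))\,A(f^j(E)),$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_speed}]
The constant $\delta<\lambda$ may increase during the proof. Fix $m$ and let $p_m=C\delta^m\geq1$ be the bound in Lemma \ref{lem_discrepancy}. Define $J_m$ by $(f^m)^*\omega^2=J_m\omega^2$, and put $a=1/p_m$. Resolve $f^m$ so that the exceptional curves of the two projections have normal crossings. If such a curve $E$ has local equation $z=0$, it contributes to the density of $J_m^{-a}\omega^2$ the factor
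$$|z|^{2\left((1+a)A(E)-aA(f^m(E))-1\right)}.$$
By Lemma \ref{lem_discrepancy} the exponent exceeds $-2$, unless $E$ is sent into $Q^+$. So $J_m^{-a}$ is integrable on $f^{-m}(X\setminus W^+)$. By H\"older's inequality, every Borel set $\Omega$ with $f^m(\Omega)\cap W^+=\emptyset$ satisfies
$$\vol f^m(\Omega)=\int_\Omega J_m\,\omega^2\geq c_m(\vol\Omega)^{1+p_m}.$$
Here we discard the null set of points whose orbit meets $I(f)\cup C(f)$.

Choose $m$ with $1+p_m<\lambda^m$ and iterate this inequality. This is legitimate since $f(W^+)\subset W^+$. For a new $\delta<\lambda$ and all $n$, we obtain
$$f^n(\Omega)\cap W^+=\emptyset\ \Longrightarrow\ \vol f^n(\Omega)\geq(c\vol\Omega)^{C\delta^n}.$$
Let $v$ be as in i., and take $W^+$ so that $v\geq-t_0$ on $W^+$. By Skoda's integrability theorem, $\vol\{v<-t\}\leq Ce^{-\e t}$. Hence $\vol\{v\circ f^n<-t\}\leq C\exp(-\e't\delta^{-n})$ for $t>t_0$. Integration in $t$ gives i.

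For ii., choose a linear section $\sigma$ from $H^{1,1}(X,\rr)$ to smooth closed forms, with $\sigma(H)=\omega$. Write $f^*\sigma(h)=\sigma(f^*h)+dd^c\gamma_h$, with $\gamma_h$ linear in $h$. Each $\gamma_h$ is a difference of quasi-p.s.h.\ functions which are smooth outside $I(f)$. So by i., $\|\gamma_h\circ f^j\|_{L^1}\leq C\|h\|\delta^j$. Now
$$(f^n)^*\omega=\sigma\big((f^*)^nH\big)+dd^c\sum_{j<n}\gamma_{(f^*)^{n-1-j}H}\circ f^j,$$
and $(f^*)^nH=\lambda^nh^++O(\delta^n)$, where $h^+$ is the class of $T^+$. Therefore
$$T^+=\sigma(h^+)+dd^c\sum_{j\geq0}\lambda^{-1-j}\gamma_{h^+}\circ f^j,$$
and the error in ii.\ is $O(n\delta^n)$. The last assertion follows from i., by writing $S$ as a smooth form plus $dd^cv$.
\end{proof}

We can now separate the orbits we are interested in from the invariant divisors.

\begin{cor}\label{cor_alternative}
Let $U$ be a connected open set whose closure is disjoint from $\supp T^+$. Then one of the following holds.
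\begin{enumerate}[\em a.]
\item $\dist(f^n(x),B^+)\to0$, uniformly for $x\notin I(f^n)$ in any compact subset of $U$.
\item There is a closed set $F$, meeting $B^+\cup B^-$ in a finite set, such that $f^n(U\setminus I(f^n))\subset F$ for all large $n$.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose $B^+\neq\emptyset$. Scale $D^+$ so that it is cohomologous to $T^+$, and write $T^+=\alpha+dd^cg$ and $G=g-u$. After adding a constant to $g$, we have $G\circ f=\lambda G$ almost everywhere. Thus $G\geq\lambda^{-n}(g\circ f^n-\sup u)$. Since $g$ is smooth on $W^+$, Proposition \ref{prop_speed} shows that $G\geq0$. We may assume $G>0$ on $W^+$.

On $U$ the function $G$ is plurisuperharmonic, so it is either positive or identically zero. If it is positive, then $u\circ f^n\leq\sup g-\lambda^nG$, which gives a. If it is zero, then $f^n(U\setminus I(f^n))$ avoids $W^+$ for all $n$. This last conclusion is trivially true when $B^+=\emptyset$, and we now deduce b.\ from it.

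By Lemma \ref{lem_Q} for $f^{-1}$, we have $Q^-\subset\supp T^+$. So we may take $W^-$ disjoint from $U$, and then all the $f^n(U\setminus I(f^n))$ avoid $W^-$ too. For $k$ as in Lemma \ref{lem_Q}, the open sets $\{x\notin I(f^{\pm k}):f^{\pm k}(x)\in W^\pm\}$ cover all but finitely many points of $B^+\cup B^-$. Take for $F$ the complement of their union.
\end{proof}

\subsection{Choice of a model}
Let $N'$ be the union of the stagnant curves not contained in $B^+\cup B^-$. We say that a stable model is {\em good} if $N'$ is empty or has a negative definite intersection matrix.

\begin{prop}\label{prop_model}
The surface $X$ is dominated by a good model.
\end{prop}

\begin{proof}
Say that a prime divisor $E$ is {\em escaping} if $\limsup_{|n|\to\infty}\lambda^{-|n|}A(f^n(E))>0$. This property depends only on the orbit of $E$, and not on the model used to compute $A$. On any stable model, an escaping curve is contracted into $Q^+$ or $Q^-$, by Lemma \ref{lem_discrepancy}. It is then a component of $(f^{\pm n})^*D^\pm=\lambda^nD^\pm$. So it is not a component of $N'$.

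Assume that there is no good model above $X$. For each $m$, take a stable model $\pi_0:Y_m\to X$ on which $\pi_{\pm m}=f^{\pm m}\circ\pi_0$ are morphisms. The intersection matrix of the curve $N'$ of $Y_m$ is not negative definite, and its off-diagonal entries are non negative. By Perron-Frobenius, this curve supports a non zero effective nef $\rr$-divisor $D$. By the Hodge index theorem we can normalize $D$ so that $D\cdot\pi_0^*H=1$.

By Lemma \ref{lem_big}, $D\cdot\pi_j^*H\geq c_0\lambda^m/2$ for $j=m$ or $j=-m$. The divisor $(\pi_j)_*D$ is supported on the fixed curve $N\subset X$. So some component $C$ of $N$ has coefficient at least $c\lambda^m$ in it, and $E=f^{-j}(C)$ has the same coefficient in $D$. Since $D$ is nef, the negativity lemma gives $D\leq\pi_0^*(\pi_0)_*D$. As $(\pi_0)_*D$ has degree $1$, (\ref{eq_skoda}) yields
$$A(f^{-j}(C))\geq c'\lambda^m,$$
with $c'>0$ independent of $m$.

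The same curve $C$ occurs for infinitely many $m$, so it is escaping. For any of these $m$, the curve $E$ is then an escaping component of the curve $N'$ of $Y_m$. This is a contradiction.
\end{proof}

\section{Areas of iterated disks}\label{sec_disks}

In this section $X$ is a good model, and $F\subset X$ is a closed set meeting $B^+\cup B^-$ in a finite set. An {\em orbit of disks} is a sequence $(\varphi_n)_{n\in\zz}$ of holomorphic maps $\dd\to X$ such that $\varphi_{n+j}=f^j\circ\varphi_n$ wherever $\varphi_n\notin I(f^j)$. Any non constant disk $\varphi$ defines such an orbit, by extending $f^n\circ\varphi$ across a discrete set. Areas are counted with multiplicity.

\begin{prop}\label{prop_gap}
Let $1\leq\delta<\lambda$ and $k\geq0$. Let $\mathcal D$ be a family of orbits of disks such that:
\begin{itemize}
\item[-] for every $n\geq k$, the disks $\varphi_n$ take values in $F$, and $\sup_{\mathcal D}\area(\varphi_n)<\infty$;
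\item[-] each orbit satisfies $\area(\varphi_n)=O(\delta^n)$ as $n\to+\infty$, with a constant that may depend on the orbit.
\end{itemize}
Then for every compact set $K'\subset X\setminus N'$, there are $n_0$ and $L$ such that $|\varphi_n'(0)|\leq L$ for all orbits in $\mathcal D$ and all $n\geq n_0$ with $\varphi_n(0)\in K'$.
\end{prop}

The total area of $\varphi_n$ need not be bounded, as the example in the introduction shows. We therefore measure areas away from $N'$, using a barrier.

Since $N'$ is negative definite, it is the support of an effective divisor whose dual line bundle is positive near $N'$ \cite{gr}. Hence there is a smooth function $\tau$ on $X\setminus N'$, tending to $-\infty$ along $N'$, with $dd^c\tau\geq\omega$ on $\{\tau<0\}$. Put $K=\{\tau\geq0\}$. Given a compact set $K'\subset X\setminus N'$, compose $\tau$ with a smooth convex increasing function which is constant near $-\infty$ and is the identity near $\tau(K\cup K')$. We get a smooth function $\psi$ on $X$, constant near $N'$, such that
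\begin{equation}\label{eq_barrier}
\mathbf 1_{K'}\,\omega\leq dd^c\psi+C_1\mathbf 1_K\,\omega,
\end{equation}
where $C_1$ does not depend on $K'$. If $N'=\emptyset$, we take $K=X$ and $\psi=0$.

As $d\psi$ has compact support in $X\setminus N'$, every positive closed current $S$ on $X\setminus N'$ satisfies
\begin{equation}\label{eq_finite}
\m(S)\leq C_1\int_KS\wedge\omega .
\end{equation}
So its trivial extension to $X$ is closed. In particular, a closed irreducible analytic curve in $X\setminus N'$ has algebraic closure.

Fix a continuous function $\rho$ with compact support in $X\setminus N'$ and $\mathbf 1_K\leq\rho\leq1$. Fix also a test function $0\leq\chi\leq1$ on $\dd$, equal to $1$ on $\frac12\dd$. For a disk $\varphi$, we put
$$a(\varphi)=\int_\dd\chi^2\,\varphi^*(\rho\omega).$$
Integration by parts in (\ref{eq_barrier}) gives
\begin{equation}\label{eq_area}
\int_\dd\chi^2\varphi^*(\mathbf 1_{K'}\omega)\leq C_1a(\varphi)+C(K').
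\end{equation}

\begin{lem}\label{lem_convex}
Given $1\leq\delta<\lambda$, there are $m\geq1$ and $a_*>0$ such that every orbit of disks with $\varphi_0(\dd)\subset F$ and $a(\varphi_0)\geq a_*$ satisfies
$$a(\varphi_m)+a(\varphi_{-m})>3\delta^ma(\varphi_0).$$
\end{lem}

\begin{proof}
Let $m$ be given by Proposition \ref{prop_growth} for $M=4C_1$. Suppose that the inequality fails for a sequence of orbits $(\varphi^i_n)$ with $t_i=a(\varphi_0^i)\to\infty$. For $j\in\{0,\pm m\}$, consider the positive currents
$$R^i_j=t_i^{-1}(\varphi^i_j)_*(\chi^2[\dd]).$$
After extraction, $a(\varphi_j^i)/t_i$ tends to a limit $b_j$, with $b_m+b_{-m}\leq3\delta^m$. By (\ref{eq_area}) we may also assume that $R_j^i\to S_j$ on $X\setminus N'$, with $\m(S_j)\leq C_1b_j$. Moreover $\m(S_0)\geq\langle S_0,\rho\omega\rangle=1$.

The $S_j$ are closed. Indeed, if $\eta$ is a test $1$-form supported in $K'$, the Cauchy-Schwarz inequality and (\ref{eq_area}) give
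$$|\langle R_j^i,d\eta\rangle|=\frac2{t_i}\left|\int\chi\,d\chi\wedge(\varphi_j^i)^*\eta\right|\leq\frac C{t_i}\left(\int\chi^2(\varphi_j^i)^*(\mathbf 1_{K'}\omega)\right)^{1/2}\longrightarrow0 .$$
We extend them trivially to $X$. Since $S_0$ is supported in $F$, it has no mass on $N$.

The map $f^j$ sends the complement of $I(f^j)\cup C(f^j)\cup N$ biholomorphically onto an open subset of $X\setminus N$. There $R_j^i\geq(f^j)_*R_0^i$, so in the limit $S_j\geq f^j_\sharp S_0$. Proposition \ref{prop_growth} now yields $3C_1\delta^m\geq\m(S_m)+\m(S_{-m})\geq4C_1\delta^m$, a contradiction.
\end{proof}

The second lemma excludes bubbling.

\begin{lem}\label{lem_bubble}
Let $(\varphi^i_n)$ be a sequence of orbits of disks with $\varphi^i_0(\dd)\subset F$ and $\varphi_0^i(0)\to y\notin N'$. Assume that there is $b$ such that $\limsup_ia(\varphi_j^i)\leq b$ for every $j\in\zz$. Then the derivatives $(\varphi_0^i)'(0)$ are bounded.
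\end{lem}

\begin{proof}
Suppose that they tend to infinity along a subsequence. By (\ref{eq_area}), for each $j$ the graphs of the $\varphi_j^i$ have locally bounded area in $\frac12\dd\times(X\setminus N')$. By Bishop's theorem and a diagonal extraction, they converge to effective analytic $1$-cycles $\Gamma_j$. The convergence holds in the sense of currents, and locally in the Hausdorff sense for the supports.

The point $(0,y)$ is not isolated in $\Gamma_0\cap(\{0\}\times X)$. Otherwise there would be a small coordinate ball $B\ni y$ and $r>0$ such that $\varphi_0^i(r\dd)$ avoids $\partial B$ for large $i$. Then $\varphi_0^i(r\dd)\subset B$, and the Cauchy estimates would bound the derivatives.

So $\Gamma_0$ contains $\{0\}\times(C\setminus N')$ for some irreducible algebraic curve $C\ni y$. This curve lies in $F$ and not in $N'$, so it is not stagnant. Whenever $f^j(C)$ is a curve of $X$, the map $f^j$ is biholomorphic near a general point of $C$, and therefore $\Gamma_j$ contains $\{0\}\times(f^j(C)\setminus N')$. By (\ref{eq_finite}), $d_j(C)\leq C_1b$ for all $j\in\zz$. This contradicts Lemma \ref{lem_exact}, applied to $f$ or to $f^{-1}$.
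\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_gap}]
Consider an orbit in $\mathcal D$, and write $a_n=a(\varphi_n)$. Suppose that $a_n>\max(a_*,a_{n-m})$ for some $n\geq k+m$. Lemma \ref{lem_convex} gives $a_{n+m}>2\delta^ma_n$, and by induction $a_{n+jm}>(2\delta^m)^ja_n$ for all $j\geq1$. This is incompatible with $a_n=O(\delta^n)$.

Hence $a_n\leq\max(a_*,a_k,\dots,a_{k+m-1})$ for all $n\geq k$, and this bound is uniform over $\mathcal D$. If the conclusion failed, we could shift suitable orbits of $\mathcal D$ by times $n_i\to\infty$ and contradict Lemma \ref{lem_bubble}.
\end{proof}

\section{The Julia set}\label{sec_julia}

We return to an arbitrary stable model $X$. We give $X/N$ the distance obtained by minimizing the length of the part of a path that lies outside $N$. The following consequence of extremality is classical (compare \cite{bs}).

\begin{lem}\label{lem_cutoff}
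Let $\beta\geq0$ be a smooth function with $\int\beta\omega\wedge T^->0$. Then $\lambda^{-n}(f^n)^*(\beta\omega)$ tends to a positive multiple of $T^+$.
\end{lem}

\begin{proof}
The masses of these currents tend to $\int\beta\omega\wedge T^-$, and their cluster values are dominated by a multiple of $T^+$. Since $f$ is birational, $\int(f^n)^*(d\beta\wedge d^c\beta\wedge\omega)$ does not depend on $n$. By the Cauchy-Schwarz inequality, $d\big((f^n)^*(\beta\omega)\big)$ therefore has mass $O(\lambda^{n/2})$. So the cluster values are closed, and we conclude by extremality.
\end{proof}

\subsection{Proof of Theorem \ref{theo_main}}
We proceed in four steps.\\

\noindent{\bf The inclusion $\supp T^+\subset J_N^+$.}
Since $T^-$ has no mass on $N$, we can take $\beta$ in Lemma \ref{lem_cutoff} with support disjoint from $N$. Let $x\notin J_N^+$. By equicontinuity and the Cauchy estimates, $Df^n$ is uniformly bounded at the points near $x$ that $f^n$ sends into $\supp\beta$. So the forms $(f^n)^*(\beta\omega)$ are uniformly bounded near $x$, and $T^+$ vanishes there.\\

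\noindent{\bf Poles belong to $\supp T^+$.}
Let $p$ be a pole, and let $C$ be a non stagnant component of $f^n(p)$. The prime divisor $E=f^{-n}(C)$ is centered at $p$. So $C$ is not contracted by any positive iterate, and $d_j(E)\geq c\lambda^j$ for large $j$, by Lemma \ref{lem_exact} for $f^{-1}$.

For general $H$, the strict transform of the curve $(f^j)^*H$ in a model containing $E$ meets $E$ in at least $d_j(E)$ points. So this curve has multiplicity at least $c\lambda^j$ at $p$. As in Lemma \ref{lem_Q}, it follows that $T^+$ has positive Lelong number at $p$.

Consequently, if $x\in I(f^n)\setminus\supp T^+$, the connected curve $f^n(x)$ is contained in $N$. Thus each $f^n$ defines a continuous map $X\setminus\supp T^+\to X/N$.\\

\noindent{\bf Equicontinuity outside $\supp T^+$.}
Let $x\notin\supp T^+$. We take coordinates near $x$ given by a linear projection to $\pd$, so that coordinate lines are pieces of hyperplane sections. Let $U$ be a coordinate ball of radius $3r$ centered at $x$, with closure disjoint from $\supp T^+$, and let $U'$ be the concentric ball of radius $r$. By the previous step, we may ignore finitely many iterates when we check equicontinuity on $U'$ at a given scale.

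Let $\pi:Y\to X$ be a good model (Proposition \ref{prop_model}), with map $f_Y$ and K\"ahler form $\omega_Y$. In this step $B^\pm$ and $N'$ refer to $Y$. Put $h_n=f_Y^n\circ\pi^{-1}$. The Green currents of $X$ and $Y$ are proportional outside the exceptional curves, on which they have no mass. So Corollary \ref{cor_alternative} applies to $\pi^{-1}(U)$. The set
$$P=N\cup\pi(N'\cup B^+)$$
is the union of $N$ and a finite set, so each of its connected components is a point of $X/N$.

In case a.\ of the corollary, for large $n$ the connected set $f^n(U'\setminus I(f^n))$ lies in a small neighborhood of one component of $P$. Its diameter in $X/N$ tends to zero, and we are done.

Assume we are in case b. For $x'\in U'$ and a unit vector $v\in\cc^2$, consider the orbit of disks in $Y$ defined by $\varphi_n(\zeta)=h_n(x'+r\zeta v)$. For large $n$ these disks take values in $F$. For fixed $n$ their areas are bounded independently of $(x',v)$, because they come from hyperplane sections.

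By Proposition \ref{prop_speed} on $Y$, the positive closed currents $h_n^*\omega_Y$ have mass $O(\delta_0^n)$ on compact subsets of $U$, for some $1<\delta_0<\lambda$. By the Crofton and Lelong formulas at $x'$, the average of $\area(\varphi_n)$ over $v$ is also $O(\delta_0^n)$. Fix $\delta\in(\delta_0,\lambda)$. Then for every $x'$ and almost every $v$, the series $\sum\delta^{-n}\area(\varphi_n)$ converges.

We apply Proposition \ref{prop_gap} to the family of all these orbits, and project to $X$. For every $\e>0$ we obtain $n_0$ and $L$ such that
$$n\geq n_0,\quad x'\in U'\setminus I(f^n),\quad\dist(f^n(x'),P)>\e\quad\Longrightarrow\quad\|Df^n(x')\|\leq L .$$
Take $\e$ small compared with the distances between the components of $P$. Consider a path of length at most $\e/L$ in $U'\setminus I(f^n)$. Either its image under $f^n$ has length at most $\e$, or this image stays within $2\e$ of a single component of $P$. In both cases its diameter in $X/N$ is at most $4\e$. This proves equicontinuity, so $J_N^+=\supp T^+$.\\

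\noindent{\bf Normality in $X$.}
We have $\supp T^+=J_N^+\subset J^+$. Suppose that some $x\in J^+$ is not in $\supp T^+$. Then the differentials $Df^n$, where they are defined, are not uniformly bounded near $x$. Apply Zalcman's lemma to suitable lines avoiding the indeterminacy points. We get affine maps $\ell_i$, converging to a constant outside $\supp T^+$, and integers $n_i$, such that $\xi_i=f^{n_i}\circ\ell_i$ converges to a non constant entire curve $\xi$. By the previous step, after extraction, $f^{n_i+j}\circ\ell_i$ converges in $X/N$ to a constant $y_j$, for each $j\geq0$. In particular $\xi(\cc)\subset N$. It remains to show that $\xi$ omits the poles.

Let $p$ be a pole, and let $C$ be a non stagnant component of $f^j(p)$. The $\xi_i$ omit $p$. Indeed, by stability $f^{n_i}$ would be a local biholomorphism at a preimage of $p$, and this preimage would be a pole outside $\supp T^+$.

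Suppose that $\xi(\zeta)=p$. Let $y$ be a general point of $C$. The image under $f^{-j}$ of a general small disk transverse to $C$ at $y$ is an irreducible germ of curve $\Delta$ at $p$, not contained in $N$. By Hurwitz's theorem there are $\zeta_i\to\zeta$ with $\xi_i(\zeta_i)\in\Delta\setminus\{p\}$. Then $f^j(\xi_i(\zeta_i))\to y$, so $y_j=y$. This cannot hold for every general $y\in C$. The proof is complete. \qed

\subsection{Proof of Theorem \ref{theo_bs}}
Now $N=\emptyset$. So $X$ is a good model, $B^\pm=\emptyset$, and \S\ref{sec_disks} applies with $F=X$ and $\rho=1$. We know that $J^\pm=\supp T^\pm$.\\

\noindent{\bf Stable manifolds.}
Let $p$ be a saddle point of period $r$. This means that its cycle avoids $C(f)$, and that one multiplier lies inside the unit circle and the other outside. Let $\varphi$ parametrize its local stable manifold, with $\varphi(0)=p$. By the stable manifold $W^s(p)$ we mean the union of the images of the $\varphi_{-nr}$, $n\geq0$.

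The differentials $Df^n$ are unbounded at every point of $\varphi(\dd)$. A dense subset of $W^s(p)$ is sent into $\varphi(\dd)$ by locally biholomorphic iterates. Hence $\overline{W^s(p)}\subset J^+$.

Conversely, the sequence $a_n=a(\varphi_n)$ is bounded for $n\geq0$. It is unbounded for $n\leq0$ by Lemma \ref{lem_bubble}, since $|\varphi_{-nr}'(0)|\to\infty$. Choose $n_i\to-\infty$, all congruent to the same $s$ modulo $r$, such that $a_{n_i}\geq a_n$ for all $n\geq n_i$. Let $S$ be a cluster value of $a_{n_i}^{-1}(\varphi_{n_i})_*(\chi^2[\dd])$. As in the proof of Lemma \ref{lem_convex}, $S$ is a positive closed current of mass $1$, and $\m(f^j_\sharp S)\leq1$ for all $j\geq0$.

We claim that $\m(f^{-j}_\sharp S)\geq c\lambda^j$ for large $j$. If $S$ has no mass on curves, this follows from (\ref{eq_diffuse}). Otherwise $S$ charges a curve whose forward degrees are bounded. This curve is not stagnant, so by Lemma \ref{lem_exact} its backward degrees are comparable to $\lambda^j$.

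Since $f^{-j}_\sharp S\leq(f^j)^*S$, Proposition \ref{prop_speed} shows that the cluster values of $\lambda^{-j}f^{-j}_\sharp S$ are dominated by a multiple of $T^+$. They are closed and non zero, so they are positive multiples of $T^+$. For $j\equiv s$ modulo $r$, the current $f^{-j}_\sharp S$ is supported in $\overline{W^s(p)}$. Therefore $J^+\subset\overline{W^s(p)}$.\\

\noindent{\bf Basins.}
Let $\mathcal B$ be the basin of an attracting cycle. It is open and disjoint from $J^+$. By analytic continuation of limit maps, $\partial\mathcal B\subset J^+$. The cycle belongs to $J^-=\supp T^-$. So Lemma \ref{lem_cutoff} applies to a function $\beta$ which is positive on the cycle and supported in a small neighborhood of it. The currents $(f^n)^*(\beta\omega)$ are supported in $\overline{\mathcal B}$. Hence $J^+\subset\overline{\mathcal B}\setminus\mathcal B$.\\

\noindent{\bf Hyperbolicity.}
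Let $\varphi$ be a holomorphic disk in $X\setminus(J^+\cup J^-)$. By normality, $b=\sup_{n\in\zz}a(f^n\circ\varphi)$ is finite. Apply Lemma \ref{lem_convex} with $\delta=1$, at times where this supremum is almost attained. If $b>a_*$, we would get $2b\geq3b$. So $b\leq a_*$, independently of $\varphi$. Lemma \ref{lem_bubble} then gives a uniform bound for $|\varphi'(0)|$. Thus the Kobayashi-Royden metric of $X\setminus(J^+\cup J^-)$ dominates a multiple of the metric of $X$.\\

\noindent{\bf Disks.}
Suppose that the upper limit in iv.\ is less than $\log\lambda$ for every $r<1$. Apply Proposition \ref{prop_gap} to the restrictions of $\varphi$ to the disks of a fixed small radius centered in a given compact subset of $\dd$. The derivatives of $f^n\circ\varphi$ are then uniformly bounded on this compact set, so the family is normal. \qed

\begin{rmk}\label{rmk_empty}
On $\pd$, the set $N$ is empty under the following two conditions: the backward orbits of the points of $I(f)$ are Zariski dense and pairwise disjoint, and each curve contracted by $f$ contains two of these points.

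Indeed, a cycle of curves must meet $I(f)$, since otherwise degrees would increase along it. It would then contain a whole backward orbit, contrary to Zariski density. If a curve contracted by $f$ were also contracted by $f^{-k}$, two of the backward orbits would merge. Both conditions are algebraic, and they allow the indeterminacy orbits of $f$ and $f^{-1}$ to approach each other arbitrarily fast.
\end{rmk}

\end{document}
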